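\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\T}{^{\top}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\inter}{int}
\newcommand{\MVE}{\textbf{MVE}}
\newcommand{\MCD}{\textbf{MCD}}
\newcommand{\SF}{\textbf{S}}

\title{\bf Minimum-Volume Ellipsoids with Log-Concave Chance Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finding the smallest ellipsoid that holds a random vector with a prescribed probability is a non-convex problem. Its solution, like the related S-functionals and minimum covariance determinant (MCD) functional of robust statistics, has been known to be unique only under symmetry assumptions. This paper shows that log-concavity suffices. First, we prove that the probability of an optimally centered ellipsoid is log-concave along geodesics of the positive definite cone. This is a (B)-theorem without symmetry. Second, we determine exactly when the smallest ellipsoid is unique: it is, unless it fits with room to spare in the set where the density is maximal. Third, we prove the same for the MCD functional and show that concentration steps reach it from every starting point. As a consequence, every convex body has a unique ellipsoid of maximal intersection for each volume between those of its John and L\"owner ellipsoids.
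\end{abstract}

\section{Introduction}\label{sec:intro}
A random vector $\xi\in\R^n$ with distribution $\Pp$ is often summarized by a small ellipsoid that holds most of its mass. Let $B$ be the Euclidean unit ball and fix $p\in(0,1)$. The best such ellipsoid solves the chance-constrained program
\[
\min_{c,A}\ \big\{\,|\det A| \ :\ \Pp[\xi\in c+AB]\ge p\,\big\}, \tag{\MVE}
\]
where $c\in\R^n$ is the center and $A$ is an invertible matrix. The ellipsoid depends on $A$ only through its \emph{shape} $AA\T$. The following examples show where this program arises.

\begin{example}\label{exa:robust}
{\bf (Robust Estimation)} The solution of (\MVE) is Rousseeuw's minimum volume ellipsoid functional of location and scatter \cite{Rou85}. Replacing the indicator of the ellipsoid by a decreasing function of the Mahalanobis distance gives the S-functionals \cite{Dav87}. A third functional from \cite{Rou85} keeps the fraction $p$ of the mass that is least dispersed:
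\[
\min_{\phi}\ \big\{\det \Sigma_\phi \ :\ 0\le\phi\le1,\ \E[\phi(\xi)]=p\big\}. \tag{\MCD}
\]
Here $c_\phi$ and $\Sigma_\phi$ are the mean and covariance matrix of the distribution $\phi\Pp/p$, and the functional returns $(c_\phi,\Sigma_\phi)$. Each of these defines a statistical parameter only if the minimizer is unique.
\end{example}

\begin{example}\label{exa:body}
{\bf (Maximal Intersection)} If $\Pp$ is uniform on a convex body $K$, then (\MVE) is equivalent to maximizing $\vol(K\cap\cE)$ over ellipsoids $\cE$ of a given volume \cite{AK18,AP22}. The maximizers interpolate between the largest ellipsoid inside $K$ (John) and the smallest one around $K$ (L\"owner). Those two are unique by classical theorems, and one asks whether the ones in between are.
\end{example}

Neither usual parametrization makes (\MVE) convex. In the variables $(c,AA\T)$, Pr\'ekopa's theorem gives a convex feasible region when $\Pp$ is log-concave, but we then minimize the concave function $\log\det$. In the variables $(A^{-1},A^{-1}c)$ with $A\succ0$, the objective $\log\det A$ is convex, but the decisions multiply $\xi$. For empirical distributions, (\MVE) and (\MCD) are NP-hard \cite{Ber06}.

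One line of earlier work is statistical. Uniqueness holds for unimodal elliptical distributions, by \cite{Dav87} for S-functionals and by \cite{BDJ93} for (\MCD). Tatsuoka and Tyler \cite{TT00} extended the former result to broader classes of symmetric distributions. They also found strictly unimodal symmetric distributions for which (\MVE) has several solutions. The asymptotic theory of (\MCD) at general distributions \cite{CL12} takes uniqueness as a hypothesis.

A second line is geometric. The (B)-theorem of Cordero-Erausquin, Fradelizi, and Maurey \cite{CFM04} says that the Gaussian measure of $e^{t\Lambda}K$ is log-concave in $t$ for an origin-symmetric convex set $K$ and a diagonal matrix $\Lambda$. Its equality cases are in \cite{HLRV23}. Artstein-Avidan and Katzin \cite{AK18} raised the uniqueness question of Example~\ref{exa:body} for symmetric bodies and tied it to the same statement for the uniform measure on a ball. Cordero-Erausquin and Rotem \cite{CR23} proved that statement for a class of measures that includes all rotation-invariant log-concave ones. The recently announced proof of the logarithmic Brunn--Minkowski conjecture \cite{Ope26} gives the case of scalar dilations for all even log-concave measures. All these results need symmetry, and the (B)-theorem is false without it \cite{NT13}. We know of no earlier uniqueness theorem for (\MVE), (\MCD), or S-functionals that covers general log-concave distributions, or even uniform distributions on general convex bodies.

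Our starting point is the work of Shen and Jiang \cite{SJ21} on Wasserstein chance constraints, which are NP-hard around an empirical distribution but convex, in the cases they treat, around a log-concave one. They integrate the probability of the safe set over its level. This replaces an indicator by a positive part $(\gamma-d)^+$, which is still log-concave, so that Pr\'ekopa's theorem applies. We use this device to turn (\MCD) into a chance-constrained program of the same type as (\MVE). A similar positive part, $\frac12(1-|x|^2)^+$, is the weight in the integration by parts that lets us dispense with symmetry. We obtain the following results for every log-concave $\Pp$.
\begin{enumerate}
\item Once the center is optimized, the constraint function of (\MVE) is log-concave along every curve $t\mapsto Ae^{t\Lambda}$ with $\Lambda$ symmetric. Since $\log|\det|$ is affine on these curves, (\MVE) is geodesically convex. The same holds for the usual S-functionals.
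\item The solution is unique if and only if $p$ is at least an explicit threshold. The threshold is zero unless the density is constant and maximal on an open set.
\item The same dichotomy holds for (\MCD). Every fixed point of the concentration step of \cite{RV99} is globally optimal. When the solution is unique, all fixed points of the sample version of the step converge to it.
\end{enumerate}
The table locates these results.
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|cc}
\hline
 & Convexity or global optimality & Uniqueness\\
\hline
(\MVE) and S-functionals & Theorem~\ref{thm:convex} & Theorem~\ref{thm:unique}\\
(\MCD) & Theorem~\ref{thm:mcd} & Theorem~\ref{thm:mcd}\\
Convex bodies & Corollary~\ref{cor:gauss} & Corollaries~\ref{cor:body} and~\ref{cor:gauss}\\
\hline
\end{tabular}
\end{center}

Section~\ref{sec:def} sets up the general model, and Section~\ref{sec:main} treats its convexity and uniqueness. Section~\ref{sec:algo} solves (\MCD), and Section~\ref{sec:bodies} turns to convex bodies. We prove Theorem~\ref{thm:convex} and the corollaries in the text. Appendix~\ref{apx:prelim} states the known results we use, and Appendix~\ref{apx:proofs} contains the other proofs.

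{\bf Notation}: $|\cdot|$ is the Euclidean norm, $\|\cdot\|_F$ is the Frobenius norm, and $(s)^+:=\max\{s,0\}$. For a symmetric matrix $H$ we write $H(x,y):=x\T Hy$. The matrices $\Lambda$ and $H$ are always symmetric, and $A$ is always invertible. We identify pairs $(c,A)$ with the same center and shape. \emph{Area} means $(n-1)$-dimensional Hausdorff measure.

\section{Key Definitions and Examples}\label{sec:def}
\begin{definition}
A distribution $\Pp$ on $\R^n$ is \emph{log-concave} if it has a density $\rho=e^{-V}$ with $V:\R^n\to\R\cup\{+\infty\}$ convex and lower semicontinuous. We write $K$ for its support and $K_*:=\{y:\rho(y)=\|\rho\|_\infty\}$ for its compact convex set of modes. If $K_*$ has an interior point, $J$ denotes the unique ellipsoid of largest volume in $K_*$. Otherwise $J:=\emptyset$.
\end{definition}
From now on $\Pp$ is log-concave. Its density is bounded, decays exponentially, and is continuous off $\partial K$.

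\begin{definition}\label{def:profile}
A \emph{profile} is an upper semicontinuous, nonincreasing, log-concave function $k:[0,\infty)\to[0,1]$ with $k(0)=1$ and $0<\int k<\infty$. Its \emph{kernel} is $\kappa(x):=k(|x|^2)$, and its \emph{radius} is $r_*:=\sup\{r:k(r^2)>0\}\in(0,\infty]$. We put
\[
F(c,A):=\E\big[\kappa\big(A^{-1}(\xi-c)\big)\big],\qquad G(A):=\max_{c}F(c,A),\qquad g:=\log G .
\]
\end{definition}
A profile is continuous except for a possible jump at $r_*^2$. The function $F$ is continuous because $\rho$ is bounded and $\kappa$ is integrable. It tends to $0$ as $|c|\to\infty$, so the maximum is attained. Our general model is
\[
\min_{c,A}\ \big\{\,|\det A| \ :\ F(c,A)\ge p\,\big\}. \tag{\SF}
\]
\begin{example}
The indicator of $[0,1]$ is a profile and gives (\MVE). The profiles $((1-s)^+)^3$ and $e^{-s/2}$ give the S-functionals with Tukey's biweight loss and with the Gaussian (Welsch) loss. The profile $(1-s)^+$ will give (\MCD).
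\end{example}

With $m:=\|\rho\|_\infty\int\kappa$, a change of variables gives $F(c,A)\le m|\det A|$.
\begin{definition}
A pair $(c,A)$ is \emph{flat} if $F(c,A)=m|\det A|$, that is, if $r_*<\infty$ and $c+r_*AB\subseteq K_*$. The \emph{threshold} of the profile is
\[
p_k:=\Pp(J)\,\frac{\int\kappa}{\vol(r_*B)}\quad\text{if } r_*<\infty,\qquad p_k:=0\quad\text{if } r_*=\infty .
\]
\end{definition}
The values of $F$ at flat pairs fill the interval $(0,p_k]$. For (\MVE), the threshold is $\Pp(J)$.

\section{Convexity and Uniqueness}\label{sec:main}
\subsection{Geodesic Convexity}
Any two shapes are joined by a curve $t\mapsto Ae^{2t\Lambda}A\T$, the shape of $Ae^{t\Lambda}$. These curves are the geodesics of the positive definite cone.

\begin{theorem}\label{thm:convex}
For every log-concave $\Pp$, every profile, and all $A$ and $\Lambda$, the function $t\mapsto G(Ae^{t\Lambda})$ is log-concave on $\R$. In particular, the shapes that are feasible for (\SF) with some center form a geodesically convex set.
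\end{theorem}

If $\rho$ is even, then $c=0$ is always optimal and Theorem~\ref{thm:convex} reduces to results of \cite{CFM04,CR23}. (In that case \cite{CR23} allows more kernels than we do.) In general the center has to move.
\begin{example}[A Fixed Center Is Not Enough]
Let $\Pp$ be uniform on $[-1,3]$ and let $k$ be the indicator of $[0,1]$. Then $F(0,e^t)=(1+e^t)/4$ for $0<t<\log3$, which is strictly log-convex.
\end{example}

The proof needs four lemmas. The first three concern smooth data.
\begin{definition}
A pair of functions $(\rho,\kappa)$ is \emph{regular} if the following hold.
\begin{enumerate}
\item[(i)] $\rho=e^{-V}$, where $V\in C^\infty(\R^n)$ and $\nabla^2V\succeq\alpha I$ for some $\alpha>0$.
\item[(ii)] $\kappa=e^{-W}$ with $W(x)=w(|x|^2/2)$, where $w\in C^\infty(\R)$ is convex, $w'(0)>0$, and $w$ is affine on some half-line $[s_0,\infty)$.
\end{enumerate}
We do not normalize $\int\rho$ or $\kappa(0)$, and we define $F$, $G$, and $g$ by the same integrals as before.
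\end{definition}
For a regular pair, let $\nu$ be the probability measure proportional to $\rho\kappa$, and put
\[
L:=\Delta-\nabla(V+W)\cdot\nabla,\qquad a(x):=w'(|x|^2/2),\qquad \hat\kappa(x):=\int_{|x|^2/2}^\infty e^{-w(s)}\,ds,\qquad \eta:=\hat\kappa/\kappa .
\]
The function $a$ lies between two positive constants. Also, $\nabla W=ax$ and $\nabla^2W\succeq w'(0)I$. We call $\hat\kappa$ the \emph{integrated kernel}. For the indicator of $B$, its analogue is $\frac12(1-|x|^2)^+$.

\begin{lemma}\label{lem:bochner}
For a regular pair and all $u\in C_c^\infty(\R^n)$,
\[
\E_\nu|\nabla u|^2+\E_\nu\big[\eta\,\|\nabla^2u\|_F^2\big]\le\E_\nu\big[(Lu)^2/a\big].
\]
\end{lemma}

\begin{lemma}\label{lem:poincare}
For a regular pair and all $h\in C_c^\infty(\R^n)$,
\[
\min_{b\in\R}\E_\nu\big[a(h-b)^2\big]\le\E_\nu|\nabla h|^2
\qquad\text{and}\qquad
\Var_\nu(h)\le\E_\nu\big[\eta|\nabla h|^2\big].
\]
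\end{lemma}
For even $V$ and odd $h$, the first inequality is due to \cite{CR23}, and it is where that paper needs symmetry. For the indicator of $B$, it becomes a lower bound on a weighted Steklov eigenvalue. Xia and Xiong \cite{XX24} proved such bounds on Riemannian manifolds by inserting a weight like $\frac12(1-|x|^2)$ into Reilly's formula. Lemma~\ref{lem:bochner} adapts their idea to densities and general kernels.

\begin{lemma}\label{lem:dual}
Suppose that a regular pair satisfies $\E_\nu[ax]=0$, and put $M:=\E_\nu[a\,xx\T]$. Then $0\preceq M\preceq I$, and for all $\theta\in\R^n$ and $h\in C_c^\infty(\R^n)$,
\[
2\,\E_\nu\big[a\,(\theta\cdot x)\,h\big]-\E_\nu|\nabla h|^2\le\tfrac12\,\theta\T(M+M^2)\theta .
\]
\end{lemma}

\begin{lemma}\label{lem:approx}
For every log-concave $\Pp$ and every profile, there are regular pairs whose functions $g_j$ converge to $g$, uniformly on compact sets of invertible matrices.
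\end{lemma}

The next proposition is the heart of the argument. Its proof follows the $L^2$ method of \cite{CFM04}. Optimality of the center, together with Lemma~\ref{lem:dual}, takes the place of symmetry.

\begin{proposition}\label{prop:hessian}
For a regular pair, $g$ is smooth. For every $A$ there is a symmetric matrix $M=M(A)$ with $0\preceq M\preceq I$ such that, for all $\Lambda$,
\[
\frac{d}{dt}\Big|_{t=0}g(Ae^{t\Lambda})=\tr(M\Lambda),\qquad
\frac{d^2}{dt^2}\Big|_{t=0}g(Ae^{t\Lambda})\le-\tfrac12\tr\big(\Lambda(M-M^2)\Lambda\big).
\]
\end{proposition}
\begin{proof}
First, $F$ is smooth because $\kappa$ is a Schwartz function. For small $\varepsilon>0$, the function $V(y)+W(A^{-1}(y-c))-\varepsilon|c|^2$ is jointly convex in $(y,c)$. By Proposition~\ref{prop:prekopa}, $\log F(\cdot,A)$ is then strongly concave. So its maximizer $c(A)$ is unique, and it is smooth in $A$ by the implicit function theorem. Replacing $\rho(x)$ by $|\det A|\,\rho(c(A)+Ax)$, we may assume that $A=I$ and $c(I)=0$. The first-order condition in $c$ reads $\E_\nu[ax]=0$. Let $M$ be as in Lemma~\ref{lem:dual}.

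Second, let $v$ be the derivative of $c(e^{t\Lambda})$ at $t=0$. Since $\nabla_cF(0,I)=0$, the first two derivatives of $g(e^{t\Lambda})$ at $0$ equal those of $\log F(tv,e^{t\Lambda})$. At $t=0$, the curve $e^{-t\Lambda}(x-tv)$ has velocity $-Z$, where $Z:=\Lambda x+v$, and acceleration $\Lambda^2x+2\Lambda v$. Put $f:=\nabla W\cdot Z$. Using $\E_\nu[ax]=0$, we find that the first derivative is $\E_\nu f=\tr(M\Lambda)$ and the second is
\begin{equation}\label{eq:second}
\Var_\nu(f)-\E_\nu\big[\nabla^2W(Z,Z)\big]-\tr(\Lambda M\Lambda).
\end{equation}

Third, we bound the variance. Take $\varphi\in C_c^\infty(\R^n)$ and put $X:=\nabla\varphi$. Note that $\nabla f=(\nabla^2W)Z+a\Lambda x$. By Proposition~\ref{prop:L},
\begin{align*}
\Var_\nu(f)-\E_\nu(f-\E_\nu f+L\varphi)^2
&=\E_\nu\Big[2\nabla f\cdot X-\|\nabla^2\varphi\|_F^2-\nabla^2(V+W)(X,X)\Big]\\
&\le\E_\nu\big[\nabla^2W(Z,Z)\big]+\sum_{i=1}^n\Big(2\E_\nu\big[a(\Lambda x)_iX_i\big]-\E_\nu|\nabla X_i|^2\Big)\\
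&\le\E_\nu\big[\nabla^2W(Z,Z)\big]+\tfrac12\tr\big(\Lambda(M+M^2)\Lambda\big).
\end{align*}
The first inequality uses $\nabla^2V\succeq0$ and $\nabla^2W(X-Z,X-Z)\ge0$. The second is Lemma~\ref{lem:dual}, with $\theta$ the $i$th column of $\Lambda$ and $h=X_i$. By Proposition~\ref{prop:L}, a suitable $\varphi$ makes $\E_\nu(f-\E_\nu f+L\varphi)^2$ arbitrarily small. Inserting the resulting bound on $\Var_\nu(f)$ into \eqref{eq:second} proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
For a regular pair, apply Proposition~\ref{prop:hessian} at each point $Ae^{t\Lambda}$. Since $M-M^2\succeq0$, the function $t\mapsto g(Ae^{t\Lambda})$ is concave. Concavity passes to the limit in Lemma~\ref{lem:approx}.
\end{proof}

\subsection{Uniqueness}
Convexity alone does not give uniqueness, but we can say exactly when it holds.

\begin{theorem}\label{thm:unique}
For every log-concave $\Pp$, every profile, and every $p\in(0,1)$, program (\SF) has a solution. The solution is unique if and only if $p\ge p_k$. In particular, (\MVE) has a unique solution if and only if $p\ge\Pp(J)$.
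\end{theorem}

The reason is the factor $M-M^2$ in Proposition~\ref{prop:hessian}. At a solution, $M=\lambda I$, where $\lambda$ is the derivative of $g$ with respect to log-volume. The value $\lambda=1$ corresponds to a flat pair, and $\lambda=0$ to probability one. In between, $g$ is strictly concave. The next two lemmas let us carry this out for nonsmooth data.

\begin{lemma}\label{lem:scale}
Fix $A$, and let $p\in(0,1)$.
\begin{enumerate}
\item[(i)] The function $\tau\mapsto g(e^\tau A)$ is nondecreasing. Its one-sided derivatives at $0$ are positive if $G(A)<1$.
\item[(ii)] The function $\tau\mapsto g(e^\tau A)-n\tau$ is nonincreasing. Its one-sided derivatives at $0$ are negative if $G(A)<m|\det A|$.
\item[(iii)] A pair $(c,A)$ solves (\SF) if and only if $F(c,A)=p$ and $G(A')\le p$ for all $A'$ with $|\det A'|=|\det A|$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:diff}
Let $F(c,A)=G(A)$. Suppose that $k$ is continuous, or that $\partial(c+r_*AB)\cap\partial K$ has area zero. Then there is a symmetric matrix $M_0$ such that, for every $H$, the function $\tau\mapsto g(Ae^{\tau H})$ is differentiable at $0$ with derivative $\tr(M_0H)$.
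\end{lemma}

\section{Solution Approach for the Minimum Covariance Determinant}\label{sec:algo}
For $c\in\R^n$ and $\Sigma\succ0$, write $d_{c,\Sigma}(y):=(y-c)\T\Sigma^{-1}(y-c)$. Since $\inter K$ is connected, there is a unique $\gamma>0$ with $\Pp[d_{c,\Sigma}(\xi)\le\gamma]=p$. Let $\cT(c,\Sigma)$ be the mean and covariance matrix of $\Pp$ conditioned on this ellipsoid. This is the \emph{concentration step} of Rousseeuw and Van Driessen \cite{RV99}.

\begin{quote}
{\bf Algorithm 1.} Choose any $c_0$ and $\Sigma_0\succ0$. For $j=0,1,\dots$, set $(c_{j+1},\Sigma_{j+1}):=\cT(c_j,\Sigma_j)$.
\end{quote}

In practice the step is applied to a sample from many starting points, because its fixed points need not be optimal. To analyze it, we use the following bound, valid for every feasible $\phi$ and every $\gamma>0$:
\begin{equation}\label{eq:cvar}
\E\big[\phi\, d_{c,\Sigma}\big]\ \ge\ p\gamma-\E\big[(\gamma-d_{c,\Sigma})^+\big].
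\end{equation}
The least value of the left side is the cost of transporting mass $p$ to the point $c$. Thus \eqref{eq:cvar} is the dual bound that \cite{SJ21} use for optimistic Wasserstein chance constraints. Its last term is $\gamma F(c,A)$ for the profile $(1-s)^+$ and $AA\T=\gamma\Sigma$, so Theorems~\ref{thm:convex} and~\ref{thm:unique} apply to it.

For the sample version, let $\xi_1,\xi_2,\dots$ be independent with law $\Pp$, and let $h_N/N\to p$. A \emph{sample fixed point} is a pair $(c,\Sigma)$ with $\Sigma\succ0$ that equals the mean and covariance matrix of $h_N$ points among $\xi_1,\dots,\xi_N$ at which $d_{c,\Sigma}$ is smallest.

\begin{theorem}\label{thm:mcd}
Let $\Pp$ be log-concave and $p\in(0,1)$.
\begin{enumerate}
\item[(i)] The solutions $(c_\phi,\Sigma_\phi)$ of (\MCD) are exactly the fixed points of $\cT$. A solution exists, and it is unique if and only if $p\ge\Pp(J)$.
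\item[(ii)] The iterates of Algorithm~1 are bounded, and all their limit points solve (\MCD). If $p\ge\Pp(J)$, they converge.
\item[(iii)] If $p\ge\Pp(J)$, then almost surely every sequence of sample fixed points converges to the solution as $N\to\infty$.
\end{enumerate}
\end{theorem}
So for log-concave data, a single run of concentration steps to a fixed point gives a consistent estimator, whatever the starting point. We do not claim a rate of convergence.

\section{Consequences for Convex Bodies}\label{sec:bodies}
In this section $K$ is a convex body, not necessarily symmetric, and $\Pp$ is uniform on $K$. Then $J$ is the John ellipsoid of $K$. Let $J'$ be its L\"owner ellipsoid.

\begin{corollary}\label{cor:body}
If $\vol(J)\le\omega\le\vol(J')$, then exactly one ellipsoid $\cE$ of volume $\omega$ maximizes $\vol(K\cap\cE)$.
\end{corollary}
\begin{proof}
The case $\omega=\vol(J')$ is L\"owner's theorem, so let $\omega<\vol(J')$. The maximum $p$ of $\Pp(\cE)$ over ellipsoids of volume $\omega$ is attained, by the compactness shown in Appendix~\ref{apx:unique}. It satisfies $\Pp(J)\le p<1$. By Lemma~\ref{lem:scale}(iii), every maximizer solves (\MVE) at level $p$. Now apply Theorem~\ref{thm:unique}.
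\end{proof}

\begin{corollary}\label{cor:gauss}
Let $\mathcal N$ be the standard Gaussian measure. For every $\Lambda$, the function
\[
t\mapsto\max_{c\in\R^n}\mathcal N(e^{t\Lambda}K+c)
\]
is log-concave. Among the volume-preserving affine images of $K$, one has the largest Gaussian measure, and it is unique up to orthogonal maps.
\end{corollary}
\begin{proof}
For $k(s)=e^{-s/2}$ we have
\[
F(c,A)=(2\pi)^{n/2}\,|\det A|\;\mathcal N\big(A^{-1}(K-c)\big)/\vol(K).
\]
Theorem~\ref{thm:convex} gives the first claim. The second follows as in Corollary~\ref{cor:body}, because $p_k=0$ and $F<1$.
\end{proof}

\appendix
\section{Preliminary Results}\label{apx:prelim}

\begin{proposition}[\cite{Pre73}]\label{prop:prekopa}
If $\Psi(c,y)$ is jointly log-concave, then $c\mapsto\int\Psi(c,y)\,dy$ is log-concave. In particular, $F(\cdot,A)$ is log-concave.
\end{proposition}

\begin{proposition}[Equality in the Pr\'ekopa--Leindler inequality \cite{Dub77}]\label{prop:dubuc}
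Let $f_+,f_-,f_0\ge0$ have the same finite positive integral over $\R^n$. Suppose that $f_0(\frac{y+y'}2)^2\ge f_+(y)f_-(y')$ for all $y,y'$. Then there is $z\in\R^n$ with $f_+(y+z)=f_-(y-z)=f_0(y)$ for almost every $y$.
\end{proposition}

\begin{proposition}[see \cite{CFM04}]\label{prop:L}
Let $\nu=e^{-U}dx$ be a probability measure with $U\in C^\infty(\R^n)$, and let $L=\Delta-\nabla U\cdot\nabla$. For smooth $h$ and $u\in C_c^\infty(\R^n)$,
\[
\E_\nu[hLu]=-\E_\nu[\nabla h\cdot\nabla u],\qquad
\E_\nu(Lu)^2=\E_\nu\big[\|\nabla^2u\|_F^2+\nabla^2U(\nabla u,\nabla u)\big].
\]
Moreover, the functions $Lu$ with $u\in C_c^\infty(\R^n)$ are dense in the mean-zero subspace of $L^2(\nu)$.
\end{proposition}

The next statement is the Glivenko--Cantelli theorem for the Vapnik--Chervonenkis class of ellipsoids.
\begin{proposition}[see Sections 2.4 and 2.6 of \cite{VW96}]\label{prop:gc}
If $\E|\psi(\xi)|<\infty$, then almost surely $\frac1N\sum_{i\le N}\psi(\xi_i)1_{\cE}(\xi_i)\to\E[\psi(\xi)1_{\cE}(\xi)]$, uniformly over all open and closed ellipsoids $\cE$.
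\end{proposition}

We also use an elementary \emph{touching principle}. Suppose that a concave function is bounded below near a point by a function that is differentiable at that point, and that the two agree there. Then the concave function is differentiable at the point, with the same derivative.

\section{Proofs}\label{apx:proofs}

\subsection{Proof of Lemma~\ref{lem:bochner}}
Put $X:=\nabla u$ and $\operatorname{div}_\rho Y:=\operatorname{div}Y-\nabla V\cdot Y$. Let $\delta:=\operatorname{div}_\rho X$ and $q:=x\cdot X$, so that $Lu=\delta-aq$. Direct differentiation gives Bochner's identity
\[
\operatorname{div}_\rho\big((\nabla^2u)X-\delta X\big)=\|\nabla^2u\|_F^2+\nabla^2V(X,X)-\delta^2 .
\]
Multiply by $\hat\kappa\rho$ and integrate by parts. Then use
\[
\nabla\hat\kappa\cdot(\nabla^2u)X=X\cdot\nabla(\nabla\hat\kappa\cdot X)-\nabla^2\hat\kappa(X,X)
\]
and integrate by parts once more. The result is
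\[
\int\big[\|\nabla^2u\|_F^2+\nabla^2V(X,X)\big]\hat\kappa\rho
=\int\big[\hat\kappa\,\delta^2+2\delta\,\nabla\hat\kappa\cdot X+\nabla^2\hat\kappa(X,X)\big]\rho .
\]
We have $\nabla\hat\kappa=-\kappa x$ and $\nabla^2\hat\kappa=\kappa(a\,xx\T-I)$. Dropping the term $\nabla^2V(X,X)\ge0$, we obtain
\[
\E_\nu\big[\eta\|\nabla^2u\|_F^2\big]\le\E_\nu\big[\eta\delta^2-2\delta q+aq^2-|X|^2\big].
\]
Convexity of $w$ gives $\int_s^\infty e^{-w}\le e^{-w(s)}/w'(s)$, that is, $\eta\le1/a$. Hence
\[
\eta\delta^2-2\delta q+aq^2\le(\delta-aq)^2/a=(Lu)^2/a. \qquad\qed
\]

\subsection{Proof of Lemma~\ref{lem:poincare}}
Choose $b$ with $\E_\nu[a(h-b)]=0$, and put $Q:=\E_\nu[a(h-b)^2]$. By Proposition~\ref{prop:L}, there are $u_j\in C_c^\infty$ with $-Lu_j\to a(h-b)$ in $L^2(\nu)$. Lemma~\ref{lem:bochner} gives $\limsup_j\E_\nu|\nabla u_j|^2\le Q$. Therefore
\[
Q=\lim_j\E_\nu[-hLu_j]=\lim_j\E_\nu[\nabla h\cdot\nabla u_j]\le\big(Q\,\E_\nu|\nabla h|^2\big)^{1/2},
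\]
which is the first inequality.

The pair $(\rho,\hat\kappa)$ is also regular. Indeed, $\hat w(s):=-\log\int_s^\infty e^{-w}$ is smooth, convex by Proposition~\ref{prop:prekopa}, and affine on $[s_0,\infty)$. Its derivative at $|x|^2/2$ is $1/\eta(x)>0$. The first inequality for this pair reads
\[
\min_b\int(h-b)^2\kappa\rho\le\int|\nabla h|^2\hat\kappa\rho,
\]
which is the second inequality. \qed

\subsection{Proof of Lemma~\ref{lem:dual}}
The function $a\,(\theta\cdot x)$ has mean zero, so there are $u_j\in C_c^\infty$ with $-Lu_j\to a\,(\theta\cdot x)$ in $L^2(\nu)$. Then
\[
\E_\nu\nabla u_j=\E_\nu[-xLu_j]\to M\theta,\qquad \E_\nu[(Lu_j)^2/a]\to\theta\T M\theta .
\]
Apply the second inequality of Lemma~\ref{lem:poincare} to each $\partial_iu_j$, sum over $i$, and combine with Lemma~\ref{lem:bochner}. This gives
\[
2\E_\nu|\nabla u_j|^2-|\E_\nu\nabla u_j|^2\le\E_\nu[(Lu_j)^2/a].
\]
Together with Jensen's inequality, we get
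\[
|M\theta|^2\le\limsup_j\E_\nu|\nabla u_j|^2\le\tfrac12\theta\T(M+M^2)\theta .
\]
Thus $M^2\preceq M$, that is, $0\preceq M\preceq I$. Finally,
\[
2\E_\nu[a(\theta\cdot x)h]=\lim_j2\E_\nu[\nabla u_j\cdot\nabla h]\le\E_\nu|\nabla h|^2+\limsup_j\E_\nu|\nabla u_j|^2 . \qquad\qed
\]

\subsection{Proof of Lemma~\ref{lem:approx}}
Let $\rho_j$ be the product of $e^{-|y|^2/j}$ and the convolution of $\rho$ with the centered Gaussian density of covariance $I/j$. By Proposition~\ref{prop:prekopa}, it satisfies condition (i) of regularity. Also, $\rho_j\to\rho$ in $L^1$.

Put $w(s):=-\log k(2s)$ for $s\ge0$ and $w(s):=0$ for $s<0$. This function is convex, nondecreasing, lower semicontinuous, and unbounded. So it is the supremum of affine functions $\ell_1,\ell_2,\dots$ with nonnegative slopes, and we may take the slope of $\ell_1$ positive. Let $w_j$ be the convolution of $s/j+\max_{i\le j}\ell_i(s)$ with an even $C_c^\infty$ probability density, chosen so narrow that values change by at most $1/j$. Then $w_j$ satisfies condition (ii). On $[0,\infty)$ we have $w_j\ge\ell_1$ and $w_j\to w$ pointwise. Hence the kernels $\kappa_j$ are uniformly bounded, and $\kappa_j\to\kappa$ in $L^1$ by dominated convergence. For every $c$,
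\[
|F_j(c,A)-F(c,A)|\le\|\kappa_j\|_\infty\|\rho_j-\rho\|_1+\|\rho\|_\infty|\det A|\,\|\kappa_j-\kappa\|_1 .
\]
So $G_j\to G$ uniformly on compact sets. In particular $G$ is continuous. Since it is also positive, the claim follows. \qed

\subsection{Proof of Lemma~\ref{lem:scale}}
The functions in (i) and (ii) are concave by Theorem~\ref{thm:convex}. The first is at most $0$ and tends to $0$ as $\tau\to\infty$, because $k$ is continuous at $0$. This proves (i).

The second is at most $\log(m|\det A|)$. It tends to this value as $\tau\to-\infty$, because for every $c\in\inter K$,
\[
e^{-n\tau}F(c,e^\tau A)=|\det A|\int\kappa(x)\rho(c+e^\tau Ax)\,dx\ \longrightarrow\ |\det A|\,\rho(c)\int\kappa .
\]
This proves (ii).

For (iii), let $(c,A)$ be a solution. If some pair with the same $|\det|$ had $F>p$, a slight contraction of it would remain feasible, which is impossible. This gives both conditions. Conversely, suppose that some $A'$ has $|\det A'|<|\det A|$ and $G(A')\ge p$. By (i) and $p<1$, dilating $A'$ until the determinants match gives $G>p$. So the two conditions imply optimality. \qed

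\subsection{Proof of Lemma~\ref{lem:diff}}
After an affine change of variables, $c=0$ and $A=I$. Write $\kappa(x)=\pi([|x|,\infty))$ for a probability measure $\pi$ on $(0,\infty)$. Then $\int r^n\,d\pi<\infty$. The measure $\pi$ has no atom except possibly at $r_*$, and none at all if $k$ is continuous. In polar coordinates,
\[
F(0,e^{\tau H})=\int d\pi(r)\int_{|\theta|=1}d\theta\int_0^{r/|e^{-\tau H}\theta|}\rho(s\theta)s^{n-1}\,ds .
\]
The area of $\partial K$ is $\sigma$-finite, so only countably many spheres centered at $0$ meet it in positive area. By the hypothesis, $\rho$ is therefore continuous at $r\theta$ for almost every $(r,\theta)$. Since $\rho$ is bounded, dominated convergence shows that the derivative at $\tau=0$ exists and equals
\[
\iint r^n\rho(r\theta)\,\theta\T H\theta\,d\theta\,d\pi(r),
\]
which is linear in $H$. The concave function $g(e^{\tau H})$ is at least $\log F(0,e^{\tau H})$, with equality at $\tau=0$. The touching principle finishes the proof. \qed

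\subsection{Proof of Theorem~\ref{thm:unique}}\label{apx:unique}
{\bf (Existence)} The program is feasible because $G(e^\tau I)\to1$. As $\rho$ decays exponentially, the densities of $\theta\cdot\xi$ with $|\theta|=1$ have a common bound $C$. Let $\sigma$ be the least singular value of $A$ and $\theta$ a corresponding unit left singular vector. Then $|A^{-1}y|\ge|\theta\cdot y|/\sigma$, so
\[
F(c,A)\le C\sigma\int_\R k(s^2)\,ds .
\]
Thus $F\ge p$ and an upper bound on $|\det A|$ keep $A$ and $A^{-1}$ bounded, and then $c$ is bounded too. A solution exists by continuity.

{\bf (The case $p\le p_k$)} Every feasible pair has $|\det A|\ge p/m$, and some flat pair attains this bound. So the solutions are the flat pairs with $|\det A|=p/m$. For $p=p_k$, this forces $c+r_*AB=J$. For $p<p_k$, contracting $J$ about different points of $J$ gives different solutions.

From now on $p>p_k$. Then no solution is flat, so every solution satisfies $G(A)=p<m|\det A|$.

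{\bf (The shape is unique)} Suppose that $A$ and $Ae^\Lambda$ both occur in solutions, with $\Lambda\ne0$. Then $\tr\Lambda=0$. Put $A_t:=Ae^{t\Lambda}$, and let $c_t$ maximize $F(\cdot,A_t)$. By Theorem~\ref{thm:convex}, every $(c_t,A_t)$ with $t\in[0,1]$ is a solution, and $g(A_t)=\log p$.

If $r_*<\infty$, the ellipsoids $c_t+r_*A_tB$ are distinct, so their boundaries meet pairwise in area zero. Hence only countably many of these boundaries meet $\partial K$ in positive area. If $r_*=\infty$, then $k$ is continuous. In both cases Lemma~\ref{lem:diff} applies at $(c_{t_0},A_{t_0})$ for some $t_0\in(0,1)$. By Lemma~\ref{lem:scale}(iii), $\tr(M_0H)=0$ whenever $\tr H=0$, so $M_0=\lambda I$. Parts (i) and (ii) of that lemma give $0<\lambda<1$.

Take $g_j$ from Lemma~\ref{lem:approx}, and let $M_j(t)$ be the matrix of Proposition~\ref{prop:hessian} for $g_j$ at $A_t$. By concavity,
\[
g_j(A_te^H)\le g_j(A_t)+\tr(M_j(t)H)\qquad\text{for all }H .
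\]
Let $M$ be any limit point of $M_j(t)$ as $j\to\infty$ and $t\to t_0$. Then $g(A_{t_0}e^H)\le g(A_{t_0})+\tr(MH)$ for all $H$, which forces $M=M_0=\lambda I$. The matrices $M_j(t)$ are bounded. So there is $\delta>0$, with $[t_0-\delta,t_0+\delta]\subseteq[0,1]$, such that
\[
M_j(t)-M_j(t)^2\succeq\tfrac12\lambda(1-\lambda)I\qquad\text{for }|t-t_0|\le\delta\text{ and all large }j .
\]
Proposition~\ref{prop:hessian} now gives
\[
g_j(A_{t_0-\delta})-2g_j(A_{t_0})+g_j(A_{t_0+\delta})\le-\tfrac14\lambda(1-\lambda)\|\Lambda\|_F^2\,\delta^2 .
\]
The left side tends to $0$, a contradiction.

{\bf (The center is unique)} Suppose that two solutions have the same shape and different centers. After an affine change of variables, they are $(v,I)$ and $(-v,I)$ with $v\ne0$. By Proposition~\ref{prop:prekopa}, $(0,I)$ is a solution too. Apply Proposition~\ref{prop:dubuc} to $f_\pm(y):=\rho(y)\kappa(y\mp v)$ and $f_0:=\rho\kappa$. With $\zeta:=z-v$, we get
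\begin{equation}\label{eq:translate}
\rho(y\pm z)\,\kappa(y\pm\zeta)=\rho(y)\kappa(y)\qquad\text{for almost every }y .
\end{equation}

We claim that $\zeta=0$. Log-concavity and monotonicity give
\[
\rho(y+z)\rho(y-z)\le\rho(y)^2,\qquad \kappa(y+\zeta)\kappa(y-\zeta)\le k(|y|^2+|\zeta|^2)^2\le\kappa(y)^2 .
\]
Let $\Omega:=\inter K\cap\{|y|<r_*\}$, which is not empty. Multiplying the two equations in \eqref{eq:translate} shows that $k(|y|^2+|\zeta|^2)=k(|y|^2)>0$ for almost every $y\in\Omega$. Suppose that $\zeta\ne0$. A nonincreasing log-concave function that takes the same positive value at two points is constant to their left. Hence $\kappa=1$ almost everywhere on $\Omega$, and $|y|^2+|\zeta|^2\le r_*^2$ on $\Omega$. As $\inter K$ is connected, it follows that $\Omega=\inter K$. Then $F(0,I)=1$, contrary to $p<1$. This proves the claim.

Now \eqref{eq:translate} says that $\rho(y\pm v)=\rho(y)$ for almost every $y$ with $|y|<r_*$. Since $\rho$ is integrable, $r_*<\infty$. By log-concavity, $\rho(y+tv)\ge\rho(y)$ for these $y$ and all $|t|\le1$. For $T:=I+vv\T/(r_*|v|)$, we conclude that
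\[
G(T)\ge F(0,T)=\det T\int\kappa(y)\rho(Ty)\,dy\ge p\det T .
\]
Put $T':=T/(\det T)^{1/n}$, and note that $\det T>1$. We apply Lemma~\ref{lem:scale}(ii) to $T$.
\begin{enumerate}
\item[(a)] If $G(T)<m\det T$, it gives $G(T')>G(T)/\det T\ge p$.
\item[(b)] If $G(T)=m\det T$, it gives $G(T')\ge m$, and $m>p$ because $(0,I)$ is not flat.
\end{enumerate}
Since $\det T'=1$, both cases contradict Lemma~\ref{lem:scale}(iii). \qed

\subsection{Proof of Theorem~\ref{thm:mcd}}
{\bf (Descent)} Let $\mathcal Q$ be the set of pairs $(c_\phi,\Sigma_\phi)$ with $\phi$ feasible for (\MCD). The feasible $\phi$ form a weak-$*$ compact subset of $L^\infty(\Pp)$, and $\E|\xi|^2<\infty$. So $\mathcal Q$ is compact and (\MCD) has a solution. Every $\Sigma_\phi$ is positive definite, because $\Pp$ has a density. The map $\cT$ takes values in $\mathcal Q$. It is continuous by dominated convergence, since $\gamma$ depends continuously on $(c,\Sigma)$.

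Let $(c,\Sigma)=(c_\phi,\Sigma_\phi)$ and $(c',\Sigma')=\cT(c,\Sigma)$. Among feasible functions, the indicator of $\{d_{c,\Sigma}\le\gamma\}$ minimizes the integral of $d_{c,\Sigma}$. Hence, as in \cite{RV99},
\[
n\Big(\frac{\det\Sigma'}{\det\Sigma}\Big)^{1/n}\le\tr(\Sigma^{-1}\Sigma')+d_{c,\Sigma}(c')\le\frac1p\E[\phi\,d_{c,\Sigma}]=n .
\]
So $\det\Sigma'\le\det\Sigma$, with equality only if $(c',\Sigma')=(c,\Sigma)$. It follows that every solution is a fixed point. It also follows, by continuity and compactness, that every limit point of Algorithm~1 is a fixed point.

{\bf (Fixed points are optimal)} Let $(c,\Sigma)$ be a fixed point with level $\gamma$. Choose $A$ with $AA\T=\gamma\Sigma$, so that $\cE:=c+AB$ has probability $p$. We use the profile $k(s)=(1-s)^+$. Replacing the positive part by the restriction to $\cE$ gives, for all $v$, $\tau$, and $H$,
\[
F(c+Av,A)\ge p\Big(1-\frac n\gamma-|v|^2\Big),\qquad
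F(c,Ae^{\tau H})\ge p\Big(1-\frac{\tr e^{-2\tau H}}\gamma\Big).
\]
Equality holds at $v=0$ and at $\tau=0$, with the common value $p':=p(1-n/\gamma)\in(0,1)$. By the first bound, Proposition~\ref{prop:prekopa}, and the touching principle, $c$ maximizes $F(\cdot,A)$. By the second bound, Theorem~\ref{thm:convex}, and the touching principle, $\tau=0$ maximizes $g(Ae^{\tau H})$ whenever $\tr H=0$. Thus $G(A')\le p'$ whenever $|\det A'|=|\det A|$. By Lemma~\ref{lem:scale}(iii), $(c,A)$ solves (\SF) at level $p'$.

Now let $\phi$ be feasible. Put $\beta:=(\det\Sigma_\phi/\det\Sigma)^{1/n}$, and choose $A'$ with $A'A'^{\top}=\gamma\Sigma_\phi/\beta$. Then $|\det A'|=|\det A|$. Inequality \eqref{eq:cvar} at $(c_\phi,\Sigma_\phi/\beta)$ gives
\begin{equation}\label{eq:beta}
pn\beta\ge p\gamma-\gamma F(c_\phi,A')\ge p\gamma-\gamma p'=pn .
\end{equation}
So $\beta\ge1$, and $(c,\Sigma)$ solves (\MCD).

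{\bf (Uniqueness)} Suppose that $(c_\phi,\Sigma_\phi)$ is a different solution. Then $\beta=1$, and \eqref{eq:beta} shows that $(c_\phi,A')$ is a second solution of (\SF) at level $p'$. By Theorem~\ref{thm:unique} and its proof, $p'<p_k$ and $(c,A)$ is flat. So $\cE\subseteq K_*$ and $\vol(\cE)<\vol(J)$, which gives $p=\Pp(\cE)<\Pp(J)$. Conversely, let $p<\Pp(J)$. Then the mean and covariance matrix of each ellipsoid in $J$ with probability $p$ form a fixed point, and there are many such ellipsoids. This proves (i) and (ii).

{\bf (Sample fixed points)} We work on the almost sure event where Proposition~\ref{prop:gc} holds for $\psi=1$, $y_i$, $y_iy_j$, and $1+|y|^2$. Let $(c_N,\Sigma_N)$ be sample fixed points. Let $\cE_N$ be the smallest closed sublevel set of $d_{c_N,\Sigma_N}$ that contains the $h_N$ selected points. Every sample point in its interior is selected. Comparing open and closed ellipsoids for $\psi=1+|y|^2$ shows that the points on $\partial\cE_N$ contribute $o(1)$ to the empirical moments of order at most two. Hence $\Pp(\cE_N)\to p$, and $(c_N,\Sigma_N)$ differs by $o(1)$ from the mean and covariance matrix of $\Pp$ conditioned on $\cE_N$.

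The ellipsoid that defines $\cT(c_N,\Sigma_N)$ has probability $p$ and is nested with $\cE_N$. So the two differ by a set of probability $o(1)$. Since $\E|\xi|^2<\infty$, we get
\[
(c_N,\Sigma_N)-\cT(c_N,\Sigma_N)\to0 .
\]
The sequence therefore approaches the compact set $\mathcal Q$, and each of its limit points is a fixed point of $\cT$. By (i), there is only one. \qed

\end{document}
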